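\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\title{Cannon--Thurston maps for complexes of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the local groups of a non-positively curved complex of hyperbolic groups admit Cannon--Thurston maps to its fundamental group, whenever the local maps are quasiisometric embeddings and the development and the fundamental group are hyperbolic. The maps are uniformly finite-to-one. This extends Mitra's theorem from graphs of groups to complexes of any dimension, with no acylindricity or finite index assumption.
\end{abstract}

\section{Introduction}

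J. Cannon and W. Thurston showed that the inclusion of a fiber group into the fundamental group of a closed hyperbolic 3-manifold extends continuously to the boundaries \cite{CT}. M. Mitra proved the same for hyperbolic normal subgroups of hyperbolic groups \cite{Mi1}, and for the vertex groups in the Bestvina--Feighn combination theorem \cite{BF,Mi2}. For arbitrary hyperbolic subgroups it is false, by an example of O. Baker and T. Riley \cite{BR}.

M. Kapovich asked for an extension of the Bestvina--Feighn theorem to complexes of groups \cite[Problem 90]{Ka}. We are concerned with the companion question: does Mitra's theorem extend to complexes of groups? Answers are known at two extremes. In the acylindrical case A. Martin showed that the local groups are quasiconvex \cite{Ma}, and P. Sardar and R. Tomar treated certain subcomplexes \cite{ST}. When the local maps have finite index images one has a metric bundle, and the map was constructed by M. Mj and P. Sardar \cite{MS}. The proofs for trees and bundles retract the whole space onto a ladder. The ladder is built from the unique paths in a tree, or from the quasiisometric sections of a bundle, and in a general complex neither is at hand.

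We answer the question for all non-positively curved complexes with hyperbolic development (Theorem \ref{ct} and Corollary \ref{local}). In negative curvature we also treat convex subcomplexes, extending the theorem of M. Kapovich and P. Sardar on subtrees \cite{KS}. All our maps are uniformly finite-to-one. For graphs of groups this was a question of G. A. Swarup, recently answered by I. Bhattacharyya, R. Halder, N. Lazarovich and M. Mj \cite{BHLM}.

The applications are in Section \ref{3}. They rest on Theorem \ref{escape}, which says that from any point on a geodesic of the subgroup one can reach the geodesic of the ambient group while moving steadily away in the complex. Moving points along lifts in this way goes back to \cite{Mi2,MS,KS}. The proof, given in Section \ref{2}, borrows the language of walls and polygons from E. Alibegovi\'c's combination theorem \cite{Al}, itself an adaptation of \cite{BF}. She cuts a disk along walls into polygons that lie in hyperbolic spaces, and accepts in each polygon an error logarithmic in its number of sides. The logarithm is harmless there because $n\log n$ is subquadratic. Here the number of sides that matter is polynomial in the very constant $k$ we are estimating, so an induction closes as soon as $C\log k\le k$.

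\section{An escape theorem}\label{2}

Let a group $G$ act cocompactly, by simplicial isometries and without inversions, on a simplicial complex $B$ whose simplices have constant curvature $\kappa\le 0$. We write $G_\sigma$ for the stabilizer of a simplex $\sigma$, and $|a-b|$ for distance in $B$. Standard facts about such complexes and about hyperbolic spaces can be found in \cite{BH}.

In a $\delta$-hyperbolic space, a side of a geodesic polygon with $N+1$ sides lies within $\delta\lceil\log_2N\rceil$ of the other sides. This is the logarithm in the resolution of polygons used in \cite{BF} and \cite[Proposition 2.1]{Al}. We need the following consequence, which is proved like the stability of quasigeodesics.

\begin{prop}\label{polygons}
Given $\delta$ and $A\ge1$ there is a constant $C$ with the following property. Let $k\ge2$, and let $\gamma_1\cdots\gamma_N$ be a concatenation of geodesics in a $\delta$-hyperbolic space such that
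\[|i-j|\le A\,(k+\operatorname{dist}(\gamma_i,\gamma_j))^A\quad\text{for all }i,j.\]
Then any geodesic $\alpha$ with the same endpoints lies within $C\log k$ of the concatenation.
\end{prop}

\begin{proof}
Let $p\in\alpha$ be at maximal distance $s$ from the concatenation. Let $p_-,p_+\in\alpha$ lie at distance $2s$ from $p$ on either side, and choose $q_-\in\gamma_i$ and $q_+\in\gamma_j$ within $s$ of them. If an endpoint of $\alpha$ is reached first, take it as both $p_\pm$ and $q_\pm$. Then $\operatorname{dist}(\gamma_i,\gamma_j)\le6s$. Go from $p_-$ to $q_-$, along the concatenation to $q_+$, and on to $p_+$. This path consists of at most $|i-j|+3$ geodesics, each at distance at least $s$ from $p$. Hence $s\le\delta+\delta\log_2(A(k+6s)^A+3)$, and so $s\le C\log k$.
\end{proof}

We impose two conditions on the action.

{\it Curvature condition.} The complex $B$ is CAT(0) and Gromov hyperbolic.

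{\it Qi-embedded condition.} Each $G_\sigma$ is hyperbolic, and it is quasiconvex in $G_\tau$ whenever $\tau$ is a face of $\sigma$.

Fix a finite subcomplex $K$ with $GK=B$, and rescale $B$ so that $\operatorname{diam}K\le1/2$. For $V\subset B$ put
\[X_V=\{g\in G: gK\cap V\ne\emptyset\}.\]
For a point $b$, the set $X_b$ depends only on the open simplex $\sigma$ containing $b$, and we also call it $X_\sigma$. The group $G_\sigma$ acts freely on $X_\sigma$ with finitely many orbits, and $X_\sigma\subset X_\tau$ when $\tau$ is a face of $\sigma$.

Choose a finite symmetric subset of $\{g:gK\cap K\neq\emptyset\}$ large enough that every $X_\sigma$ spans a connected subgraph of the resulting Cayley graph $X$. Since $B$ is connected, so is $X$. We write $d$ for its metric, and regard $X_V$ as a full subgraph with its own path metric $d_V$. The graphs $X_\sigma$ are uniformly hyperbolic, and the inclusions $X_\sigma\subset X_\tau$ are uniform quasiisometric embeddings.

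Let $U\subset B$ be nonempty, closed and convex, with nearest point projection $\rho$.

{\it Strict convexity condition.} There is a constant $c$ such that, whenever $|\rho(a)-\rho(a')|>c$, the segment $[a,a']$ meets an open simplex whose closure contains a point of $U$ within $c$ of $\rho(a)$.

\begin{remark}\label{strict}
The condition is vacuous if $U$ is bounded. It also holds for every convex subcomplex $U$ when $B$ is CAT($\kappa$) with $\kappa<0$. Indeed, $B$ has finitely many shapes, so for some $\epsilon>0$ the $\epsilon$-neighborhood of $U$ is covered by the open stars of the vertices of $U$. If $c$ is large, the exponential convergence of geodesics brings $[a,a']$ into this neighborhood within a bounded distance of $\rho(a)$.
\end{remark}

As $B$ is hyperbolic, we may enlarge $c$ so that $c\ge1$ and so that, for every closed convex set $W$ with projection $\rho_W$,
\begin{equation}\label{contract}
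|\rho_W(a)-\rho_W(a')|>c\quad\Longrightarrow\quad[a,a']\text{ passes within $c$ of }\rho_W(a).
\end{equation}
Put $D=5c$. For each $g\in G$ choose $\pi(g)\in gK$, taking it in $U$ if $g\in X_U$. The {\it height} $h(g)$ is the distance from $\pi(g)$ to $U$. Both $\pi$ and $h$ are 1-Lipschitz on $G$.

A {\it $k$-ascent from level $r$} is a sequence $p_0,p_1,\ldots$ of vertices of $X$ with
\[d(p_j,p_{j+1})\le k\quad\text{and}\quad|h(p_j)-r-jD|\le k\quad\text{for all }j.\]
A finite ascent {\it reaches} a set if its last point is within $k$ of that set. Heights grow linearly along an ascent, so it is a $(k,2k)$-quasigeodesic in $X$, and its image under $\pi$ is one in $B$.

\begin{thm}\label{escape}
Assume the curvature, qi-embedded and strict convexity conditions, and suppose that $X$ and $X_U$ are hyperbolic. There is a constant $k$ with the following property. If $\alpha$ is a geodesic in $X_U$ and $\beta$ is a geodesic in $X$ with the same endpoints, then every vertex of $\alpha$ starts a $k$-ascent from level $0$ that reaches $\beta$.
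\end{thm}

We first show that $X_V$ is hyperbolic for bounded convex $V$. We then push $\beta$ toward $U$ one level at a time. This cuts the region between $\beta$ and $X_U$ into polygons, each lying in such an $X_V$, and the ascents are found by crossing the polygons in turn.

\medskip
{\it Claim 1:} There is a nondecreasing function $\phi$ with the following property. Let $x\in X_a$ and $y\in X_b$, and let $\sigma_0,\ldots,\sigma_l$ be the open simplices met by $[a,b]$, in order. Then $x$ is joined to $y$ by a path of length at most $\phi(d(x,y))$ that runs through $X_{\sigma_0},\ldots,X_{\sigma_l}$ in turn. In particular, $d\le d_V\le\phi\circ d$ on $X_V$ for every convex $V$.

{\it Proof of Claim.} Of two consecutive $\sigma_i$, one is a face of the other, so a path of this form exists. To bound its length, translate $x$ to $1$. For a given value of $d(x,y)$ there are finitely many choices of $y$, $\sigma_0$ and $\sigma_l$. It remains to see that only finitely many sequences occur with given first and last terms (compare the finiteness lemma of \cite{Ma}).

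By a theorem of Bridson, $l$ is bounded in terms of $|a-b|$ \cite[I.7.28--29]{BH}. Say that two sequences have the same type if there are isometries between corresponding simplices that respect the face inclusions and are the identity on the first and last terms. There are finitely many types. If two sequences have the same type, copy the geodesic $[a,b]$ from the first into the second. The copy joins $a$ to $b$ and has the same length, so it equals $[a,b]$. Thus the sequences coincide. \qed

\medskip
{\it Claim 2:} For each $R$ there is $\Delta$ such that $X_V$ is $\Delta$-hyperbolic whenever $V$ is convex and of diameter at most $R$. Moreover, let $a,b\in V$, $x\in X_a$ and $y\in X_b$. Geodesics from $x$ to $y$ in $X_V$ and in $X_{[a,b]}$ are at Hausdorff distance at most $\Delta$, and they come within $\Delta$ of $X_w$ for every $w\in[a,b]$.

{\it Proof of Claim.} In this proof bounds may depend on $R$. By Claim 1, bounded distances in $X$ and in $X_V$ are the same thing.

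Call a sequence of simplices $\tau_1,\ldots,\tau_l$ a {\it chain} if, of any two consecutive terms, one is a face of the other. Form the disjoint union of the $X_{\tau_i}$, and join by an edge the two copies of each vertex of $X_{\tau_i}\cap X_{\tau_{i+1}}$. The resulting graph $Z$ consists of $l$ hyperbolic spaces glued along quasiisometrically embedded subspaces. So $Z$ is hyperbolic and its pieces are quasiisometrically embedded, with constants depending only on $l$. This is the easy case of \cite{BF}; see also \cite{KS}.

The chain {\it covers} a segment $J$ if $J$ can be cut into closed subsegments, possibly points, that lie in the open stars of successive terms $\tau_i,\tau_{i+1},\ldots,\tau_j$. If $w$ is in the subsegment assigned to $\tau_m$, then $X_w\subset X_{\tau_m}$. These inclusions give a map $X_J\to Z$. When $l$ is bounded and $J$ has length at most $R$, this map is a uniform quasiisometric embedding, for the following three reasons.
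\begin{itemize}
\item It is coarsely well defined and coarsely Lipschitz, because the paths of Claim 1 lift to $Z$.
\item It is uniformly proper, because the natural map $Z\to X$ is 1-Lipschitz and $d_J\le\phi\circ d$.
\item Its image is quasiconvex, being coarsely a connected union of boundedly many quasiconvex sets $X_\sigma$.
\end{itemize}

Write $[x,y]_{ab}$ for a geodesic of $X_{[a,b]}$. The simplices met by $[a,b]$ form a chain that covers it, and a path in $Z$ from the first piece to the last visits every piece. Therefore $[x,y]_{ab}$ comes boundedly close to $X_w$ for each $w\in[a,b]$.

Now let $b'\in V$ and $y'\in X_{b'}$. We show that $[x,y']_{ab'}$ lies in a bounded neighborhood of $[x,y]_{ab}\cup[y,y']_{bb'}$. Choose $\epsilon>0$ so that every ball of radius $2\epsilon$ lies in the open star of a vertex.

Suppose first that $|b-b'|\le\epsilon$. Then $[a,b]$ and $[a,b']$ are $\epsilon$-close when parametrized proportionally to arc length. Cut them into corresponding pieces of length at most $\epsilon$. For each pair of pieces choose a vertex whose open star contains both, the last star containing $[b,b']$ as well. Between consecutive vertices insert the simplex they span. This chain has bounded length and covers all three segments. Our three paths become a quasigeodesic triangle in $Z$, which is thin.

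In general, cut $[b,b']$ at boundedly many points $b=w_0,\ldots,w_m=b'$, spaced at most $\epsilon$ apart. Choose $y_i\in X_{w_i}$ boundedly close to $[y,y']_{bb'}$, with $y_0=y$ and $y_m=y'$. A chain covering $[b,b']$ shows that each $[y_i,y_{i+1}]_{w_iw_{i+1}}$ lies boundedly close to $[y,y']_{bb'}$. The assertion follows from $m$ applications of the first case.

Taking $y=y'$ shows that $[x,y]_{ab}$ depends only on $x$ and $y$, up to bounded Hausdorff distance. We finish with the criterion of \cite[Proposition 3.1]{Bo}. Suppose that any two vertices $x,y$ of a graph lie in a connected subgraph $L(x,y)$, which has bounded diameter when $x$ and $y$ are equal or adjacent, and which always lies in a bounded neighborhood of $L(x,z)\cup L(z,y)$. Then the graph is hyperbolic, and $L(x,y)$ is at bounded Hausdorff distance from every geodesic from $x$ to $y$, with constants depending only on the two bounds. \qed

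\medskip
In particular, $X_{V'}$ is quasiconvex in $X_V$ for every convex $V'\subset V$. From now on $\Delta$ is the constant for $R=100c$. The constants in Claims 3--5 depend only on the action, on $c$ and on the hyperbolicity constant of $X$.

Let $\beta:[0,n]\to X$ be a geodesic with endpoints in $X_U$; all times will be integers. The {\it levels} are $r=0,D,2D,\ldots$. Let $\rho_r$ be the projection to the closed $r$-neighborhood $N_r(U)$, and put
\[b_r(t)=\rho_r(\pi(\beta(t))).\]
The function $b_r$ is 1-Lipschitz, $b_r=\rho_r\circ b_{r+D}$, and $|b_r(t)-b_{r+D}(t)|\le D$.

Let $V_r(t)$ and $V'_r(t)$ be the closed balls about $b_r(t)$ of radii $50c$ and $2c$, except that $V'_0(t)$ is also intersected with $U$. We define vertices $y_r(t)$ by downward induction. For $r$ above the heights of all vertices of $\beta$, put $y_r(t)=\beta(t)$. Otherwise let $y_r(t)$ be a vertex of $X_{V'_r(t)}$ nearest to $y_{r+D}(t)$ in the metric of $X_{V_r(t)}$. Then $y_0(t)\in X_U$, and
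\begin{equation}\label{position}
|\pi(y_r(t))-b_r(t)|\le3c,\qquad y_r(t)=\beta(t)\ \text{ if }\ h(\beta(t))\le r.
\end{equation}

An interval $I=[s,t]$ is a {\it run at level $r$} if it has the following two properties:
\begin{enumerate}
\item[(a)] $|b_r(u)-b_r(s)|\le17c$ for all $u\in I$;
\item[(b)] either $|b_r(s)-b_r(t)|\ge4c$, or $I=[0,n]$.
\end{enumerate}
Its {\it wall} is a geodesic from $y_r(s)$ to $y_r(t)$ in $X_J$, where $J=[\pi(y_r(s)),\pi(y_r(t))]$. Note that $J$ lies within $20c$ of $b_r(s)$.

Any interval $[s,t]$ satisfying (b) can be subdivided into runs at level $r$. Starting from $s$, cut each time $b_r$ first gets at least $8c$ away from its value at the previous cut. If some cut was made and the last piece fails (b), merge it with the piece before it. Since $\rho_r$ is 1-Lipschitz, property (b) passes from level $r$ to level $r+D$. Hence every run at level $r$ can be subdivided into runs at level $r+D$.

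\medskip
{\it Claim 3:} Let $[s,t]$ be a run at level $r$, and let $V=V_r(s)$. Its wall lies in a bounded neighborhood of any geodesic $\gamma$ of $X_V$ from $y_{r+D}(s)$ to $y_{r+D}(t)$.

{\it Proof of Claim.} If $[s,t]=[0,n]$, the two paths have the same endpoints and Claim 2 applies. So assume $|b_r(s)-b_r(t)|\ge4c$. Put $a=\pi(y_{r+D}(s))$ and $a'=\pi(y_{r+D}(t))$. Both points lie in $V_r(s)\cap V_r(t)$.

We have $|\rho_r(a)-b_r(s)|\le c$. Indeed, if $h(\beta(s))\le r+D$, then $a=\pi(\beta(s))$ and the two points agree. Otherwise $b_{r+D}(s)$ is at distance $5c$ from $N_r(U)$ and within $3c$ of $a$. The segment joining it to $a$ then stays at least $2c$ from $N_r(U)$, and (\ref{contract}) applies. In the same way $|\rho_r(a')-b_r(t)|\le c$.

Hence $|\rho_r(a)-\rho_r(a')|>c$. By (\ref{contract}), or by strict convexity when $r=0$, the segment $[a,a']$ contains a point $w$ with $X_w\subset X_{V'_r(s)}$. By Claim 2, $\gamma$ comes within $\Delta$ of the quasiconvex set $X_{V_r'(s)}$. It therefore passes boundedly close to $y_r(s)$, the nearest point of that set to its initial vertex.

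The same argument in $X_{V_r(t)}$, whose geodesics are close to those of $X_V$ by Claim 2, shows that $\gamma$ passes boundedly close to $y_r(t)$. The claim now follows from Claim 2 and the hyperbolicity of $X_V$. \qed

\medskip
The next claim counts the sides of a polygon. It is where the hyperbolicity of $X$ enters.

\medskip
{\it Claim 4:} There is a constant $A$, independent of $k\ge2$, with the following property. Let $I_1,\ldots,I_N$ be consecutive runs at level $r$. If $k$-ascents from level $r$ start at $q$ and $q'$, and reach $\beta(I_i)$ and $\beta(I_j)$ respectively, then
\[|i-j|\le A\,(k+d(q,q'))^A.\]

{\it Proof of Claim.} Assume $i<j$. Let $\beta'$ be a subarc of $\beta$ from a vertex of $\beta(I_i)$ to a vertex of $\beta(I_j)$, these vertices being within $k$ of the ends of the ascents.

A $(\lambda,\mu)$-quasigeodesic in a $\delta$-hyperbolic space is at Hausdorff distance $O(\lambda^2(\mu+\delta))$ from a geodesic with the same endpoints \cite{GS}. So there is a number $M$, bounded by a polynomial in $k$, with two properties. First, $\beta'$ lies within $M$ of the union of the two ascents and a geodesic $[q,q']$. Second, for points $p_l,p_m$ of one ascent with $l\le m$, the segment $[\pi(p_l),\pi(p_m)]$ lies within $M$ of $\{\pi(p_l),\ldots,\pi(p_m)\}$.

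Call a point of an ascent {\it high} if its index exceeds $2M+k+c$. Its height then exceeds $r+2M+c$. Consider a segment in $B$ whose ends are within $M$ of the images of two high points of the same ascent. By convexity of the metric, it stays within $2M$ of images of high points, and so stays more than $c$ from $N_r(U)$. By (\ref{contract}), its ends have projections at most $c$ apart. Thus $\rho_r\circ\pi$ maps the vertices of $\beta'$ that are within $M$ of high points into a union of two sets of diameter at most $c$.

Every other vertex of $\beta'$ is within $d(q,q')+M+k(2M+k+c)$ of $q$. As $\beta$ is a geodesic, these vertices lie in a subarc $\beta''$ of at most twice that length. Since $b_r$ is 1-Lipschitz, a subarc of $\beta'$ that misses $\beta''$ has image of diameter at most $2c+1<4c$. By (b), each of $\beta(I_{i+1}),\ldots,\beta(I_{j-1})$ must meet $\beta''$. This bounds their number as required. \qed

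\medskip
{\it Claim 5:} There is a constant $k$ with the following property. If $I$ is a run at level $r$, and $h\circ\beta\ge r-39c$ on $I$, then every vertex $p$ of its wall starts a $k$-ascent from level $r$ that reaches $\beta(I)$.

{\it Proof of Claim.} Let $I=[s,t]$ and $V=V_r(s)$. The hypothesis gives $|h(p)-r|\le60c$. We require $k\ge\max(60c,\Delta)$, and will impose one more condition on $k$ below.

Suppose that $h\circ\beta\le r$ on $I$. Then $\beta(I)$ lies in $X_V$, where it is a geodesic, and by (\ref{position}) it has the same endpoints as the wall. So $p$ is within $\Delta$ of $\beta(I)$, and the one-term sequence $p$ is the required ascent. For large $r$ this is the only case, so we may argue by downward induction on $r$.

In the remaining case some point of $b_r(I)$ is at distance exactly $r$ from $U$. By (a),
\[h\circ\beta\ge r-34c=(r+D)-39c\quad\text{on }I.\]
Subdivide $I$ into runs $I_1,\ldots,I_N$ at level $r+D$. The inductive hypothesis applies to each of them. Their walls lie in $X_V$ and form a path from $y_{r+D}(s)$ to $y_{r+D}(t)$.

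Replace the wall of $I_j$ by a geodesic $\gamma_j$ of $X_V$ with the same endpoints. This moves it by at most $\Delta$. Since $d\le d_V$, the inductive hypothesis and Claim 4 show that $\gamma_1\cdots\gamma_N$ satisfies the hypothesis of Proposition \ref{polygons} in $X_V$, with a constant $A$ independent of $k$. Together with Claim 3, the proposition puts $p$ within $C\log k$ of a vertex $p'$ of the wall of some $I_j$. The constant $C$ does not depend on $k$, $r$ or $\beta$.

We fix $k$ at the outset so large that $C\log k\le k$. Putting $p$ in front of the ascent that starts at $p'$ then gives a $k$-ascent from level $r$. \qed

\medskip
If $\operatorname{diam}U\le c$, Theorem \ref{escape} is now proved. The interval $[0,n]$ is a run at level $0$, and by Claim 2 its wall is within $\Delta$ of $\alpha$. It suffices to change the first point of an ascent and enlarge $k$. This is the only case needed for the local groups.

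Claims 3--5 use the action only through Claims 1 and 2. So this bounded case remains true if $B$ and $X$ are replaced by a closed convex set $W$ and the graph $X_W$, provided $X_W$ is hyperbolic. We use this once, to treat unbounded $U$. From here on $k$ is fixed and bounds may depend on it.

\medskip
{\it Claim 6:} The walls at level $0$ are uniform quasigeodesics in $X_U$.

{\it Proof of Claim.} Let $I=[s,t]$ be a run at level $0$, and put $b=b_0(s)$. Its wall is a geodesic of $X_J$, for a segment $J\subset U$ lying within $20c$ of $b$. Take a subpath of the wall with $\ell$ vertices, and a geodesic $\alpha'$ of $X_U$ with the same endpoints and $\ell'$ vertices. We must bound $\ell/\ell'$.

Apply the bounded case with $U$, $X_U$ and $J$ in the roles of $B$, $X$ and $U$, and with $40c$ in place of $c$. Every vertex of the subpath starts a sequence in $X_U$ that has bounded steps, recedes linearly from $J$ in $B$, and ends boundedly close to $\alpha'$. These sequences are uniform quasigeodesics in $X$.

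If $\ell/\ell'$ is large, many of the sequences end near the same vertex of $\alpha'$. Since $X$ has bounded valence, two of these start at vertices $p,p'$ that are far apart in $X$. A geodesic $[p,p']$ of $X$ lies in a bounded neighborhood of the two sequences. So a vertex $z$ in the middle of $[p,p']$ has bounded height, while $|\pi(z)-b|$ is large.

However, $[p,p']$ also lies in a bounded neighborhood of the union of $\beta(I)$ and the ascents that Claim 5 provides for $p$ and $p'$. On this union the distance from $\pi(\cdot)$ to $b$ is bounded in terms of the height. For $\beta(I)$ this follows from (a), and for the ascents it holds because the height bounds the index. This is a contradiction once $\ell/\ell'$ is large enough. \qed

\begin{proof}[Proof of Theorem \ref{escape}]
Subdivide $[0,n]$ into runs at level $0$. Their walls form a path in $X_U$ with the same endpoints as $\alpha$. By Claim 6, each wall is at bounded Hausdorff distance from a geodesic of $X_U$ with the same endpoints. By Claims 4 and 5, Proposition \ref{polygons} applies to these geodesics in $X_U$. So every vertex of $\alpha$ is boundedly close to a vertex of a wall, which starts an ascent reaching $\beta$. Change the first point of that ascent and enlarge $k$.
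\end{proof}

\section{Application to Cannon--Thurston maps}\label{3}

We now turn Theorem \ref{escape} into statements about subgroups.

\begin{definition}
Let $H$ be a hyperbolic subgroup of a hyperbolic group $G$. A {\it Cannon--Thurston map} is a map $\partial H\to\partial G$ that extends the inclusion continuously to $H\cup\partial H$.
\end{definition}

\begin{thm}\label{ct}
Let a hyperbolic group $G$ act on a complex $B$ as in Section \ref{2}, satisfying the curvature and qi-embedded conditions. Let $H$ be one of the following:
\begin{enumerate}
\item the stabilizer of a simplex;
\item a hyperbolic subgroup that acts cocompactly on a convex subcomplex $U$ and contains the stabilizer of every simplex of $U$, where $U$ satisfies the strict convexity condition.
\end{enumerate}
Then the Cannon--Thurston map $\partial H\to\partial G$ exists, and there is a finite bound on the cardinality of its fibers. Moreover, $H$ is at most exponentially distorted in $G$.
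\end{thm}

\begin{proof}
In the first case let $U$ be the barycenter of the simplex. In both cases $H$ acts freely and cocompactly on the connected graph $X_U$. So $X_U$ is hyperbolic, and we may work with the inclusion $X_U\subset X$. Let $k$ be given by Theorem \ref{escape}. All ascents below are from level $0$, and $C$ denotes constants depending only on the action and on $U$.

{\it Existence.} Fix $w\in X_U$. By Mitra's criterion \cite[Lemma 2.1]{Mi2}, it suffices to show that the Gromov product $(x\,|\,y)_w$ in $X$ tends to infinity with $d_U(w,\alpha)$, uniformly over geodesics $\alpha$ of $X_U$ with endpoints $x,y$. In view of Claim 1, this follows from the inequality
\begin{equation}\label{modulus}
(x\,|\,y)_w\ \ge\ \frac{d(w,\alpha)}{k+1}-C,
\end{equation}
which we now prove.

On geodesics of $X_U$ from $w$ to $x$ and from $w$ to $y$, choose vertices $p$ and $p'$ that are boundedly close to each other and to $\alpha$. They start ascents that reach vertices $z\in[w,x]$ and $z'\in[w,y]$ on the corresponding geodesics of $X$. For the $j$-th point $p_j$ of the first ascent,
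\[d(w,p_j)\ \ge\ \max\{\,j-k,\ d(w,p)-jk\,\}\ \ge\ \frac{d(w,p)}{k+1}-k.\]
The same estimate holds for the second ascent. A geodesic $[z,z']$ of $X$ lies in a bounded neighborhood of the two ascents. So it stays at distance at least $d(w,\alpha)/(k+1)-C$ from $w$. This bounds from below each of $(x\,|\,z)_w=d(w,z)$, $(z\,|\,z')_w$ and $(z'\,|\,y)_w=d(w,z')$, and (\ref{modulus}) follows.

{\it Distortion.} Let $x,y\in X_U$ with $d(x,y)=n$. Heights on a geodesic of $X$ from $x$ to $y$ are at most $n$, so an ascent that reaches it has at most $n+2k$ steps. Hence a geodesic of $X_U$ from $x$ to $y$ lies in the ball of radius $Cn+C$ about $x$ in $X$. Its vertices are distinct, so its length is at most exponential in $n$.

{\it Fibers.} Let $\xi_1,\ldots,\xi_m\in\partial X_U$, with $m\ge2$, be distinct points with the same image $\eta$. Let $\ell_{ij}$ be a geodesic line in $X_U$ from $\xi_i$ to $\xi_j$. Apply Theorem \ref{escape} to segments exhausting $\ell_{ij}$. The corresponding geodesics of $X$ converge to $\eta$. By local finiteness, each vertex $p$ of $\ell_{ij}$ starts an infinite $k$-ascent $p(0),p(1),\ldots$ converging to $\eta$. Fix one for each $p$.

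Uniform quasigeodesic rays with the same endpoint are eventually uniformly close, and they are close throughout if they start close together. Along an ascent, the height determines the index up to bounded error. So there is $M$, independent of the $\xi_i$, such that $d(p(n),p'(n))\le M$ for all large $n$, and for all $n$ if $p$ and $p'$ are adjacent.

Choose a vertex $o_{ij}$ on each $\ell_{ij}$. For each $i$ choose a ray $R_i$ to $\xi_i$ contained in one of the lines. Take the rays so far out that every geodesic of $X_U$ from $R_i$ to $R_j$ passes boundedly close to $o_{ij}$. Fix $n$ so large that the points $p(n)$, for $p$ among the $o_{ij}$ and the initial vertices of the $R_i$, all lie within $M$ of one of them, say $z$.

Let $L>M$. As $p$ runs along $R_i$, the point $p(n)$ moves in steps of size at most $M$ and tends to infinity. So some $p_i\in R_i$ satisfies
\[L\le d(z,p_i(n))\le L+M.\]

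Suppose that $p_i(n)=p_j(n)$ for some $i\ne j$. A geodesic $[p_i,p_j]$ of $X$ then lies in a bounded neighborhood of the first $n$ steps of these two ascents. By Theorem \ref{escape}, some ascent starts boundedly close to $o_{ij}$ and reaches $[p_i,p_j]$. It ends boundedly close to, say, $p_i(l)$ with $l\le n$. Continue it by $p_i(l),p_i(l+1),\ldots$. The result is an ascent with a uniform constant, which starts near $o_{ij}$, passes through $p_i(n)$ and converges to $\eta$. Comparing it with the ascent of $o_{ij}$ gives $d(p_i(n),o_{ij}(n))\le C$, with $C$ independent of $L$. Hence $L\le M+C$.

So if we take $L=M+C+1$, the points $p_i(n)$ are distinct. Therefore $m$ is at most the number of vertices in a ball of radius $L+M$ in $X$.
\end{proof}

A finite non-positively curved complex of groups is developable and has CAT(0) development \cite[II.12.28]{BH}. After barycentric subdivision its fundamental group acts as in Section \ref{2}. Together with Remark \ref{strict}, this gives the following.

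\begin{cor}\label{local}
Consider a finite non-positively curved complex of hyperbolic groups whose local maps are quasiisometric embeddings. If its development and its fundamental group are hyperbolic, then every local group admits a uniformly finite-to-one Cannon--Thurston map to the fundamental group. If the development is CAT($-1$), the same holds for every hyperbolic subgroup that acts cocompactly on a convex subcomplex and contains the stabilizers of its cells.
\end{cor}

The CAT(0) hypothesis cannot simply be omitted. Let $H<G$ be the pair of Baker and Riley \cite{BR}. Take a Cayley graph of $G$ for a generating set that includes generators of $H$. Cone off the whole graph, and also each translate of the Cayley graph of $H$. The result is a simply connected, cocompact $G$-complex of bounded diameter, with hyperbolic vertex stabilizers and finite edge stabilizers. One vertex stabilizer is $H$, which has no Cannon--Thurston map. We do not know whether strict convexity can be omitted from the second case of Theorem \ref{ct}. Our argument does not cover unbounded subcomplexes that run alongside long flat strips.

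\end{document}
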